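\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\R{{\mathbb{R}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\eps{{\varepsilon}}
\newcommand\ii{{\mathrm{i}}}
\newcommand\pa{{\mathfrak{p}}}
\newcommand\tr{\operatorname{trace}}
\newcommand\dist{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Random regular graphs: Sharp delocalization of quasimodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Backhausz and Szegedy showed that an approximate eigenvector of a random $d$-regular graph on $n$ vertices looks locally like a Gaussian wave of some variance $\sigma^2\le1$, the missing mass being carried by $o(n)$ vertices. We determine how much mass can be missing. For a spectral window in the bulk, the answer is the top eigenvalue of a sine kernel operator. In particular, Berry's random wave law with variance one, recently established for exact eigenvectors, holds simultaneously for all bulk quasimodes of width $o(1/\log n)$, and this width is best possible.

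We also find the order of the $\ell^2\to\ell^p$ norm of every bulk spectral projection, for $p>2$ close to $2$. The proofs rest on a replacement argument loosely resembling that in the four moment theorem for eigenvectors of Tao and Vu.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be drawn uniformly from the simple $d$-regular graphs on $\{1,\dots,n\}$, where $d\ge3$ is fixed and $dn$ is even, and let $A$ be its adjacency matrix. Put
$$q:=d-1,\qquad \ell:=\log_q n.$$
The eigenvalues of $A$ are asymptotically distributed according to the Kesten--McKay law $\rho$ on $[-2\sqrt q,2\sqrt q]$. We fix a compact interval $\mathcal K\subset(-2\sqrt q,2\sqrt q)$, and write $P_I$ for the spectral projection of $A$ to an interval $I$.

There are two natural ways to say that a unit vector $u\in\R^n$ has energy $E\in\mathcal K$ up to an error $w$.
\begin{enumerate}
\item[(i)] One can ask that $u$ lie in the range of $P_I$, where $I=[E-w,E+w]$.
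\item[(ii)] One can ask only that $\|(A-E)u\|\le w$. We then call $u$ a \emph{$w$-quasimode} at energy $E$.
\end{enumerate}
This paper asks how small $w$ must be for \emph{all} such vectors to spread over the graph like a random wave, and how badly this fails for larger $w$.

{\it Notations.} Both $X\ll Y$ and $X=O(Y)$ mean $|X|\le CY$, and $X\asymp Y$ means $X\ll Y\ll X$. Constants may depend on $d$, $\mathcal K$ and other parameters declared fixed, and $o(1)$ refers to $n\to\infty$. An event of probability $1-o(1)$ holds \emph{asymptotically almost surely} (a.a.s.). We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $1_S$ for the coordinate projection to $S$. The numbers $u^*(1)\ge\dots\ge u^*(n)$ are the magnitudes of the coordinates of $u$ in decreasing order.

\begin{definition}[Gaussian waves]
Let $\mathbb T$ be the $d$-regular tree. The \emph{Gaussian wave} $\Psi_E$ is the unique centered, automorphism invariant Gaussian process on $\mathbb T$ which has variance one and satisfies $\sum_{y\sim x}\Psi_E(y)=E\Psi_E(x)$; see \cite{Elon2}. Let $\gamma_{E,\sigma}$ be the law of $\sigma\Psi_E$. The \emph{local distribution} $\nu_u$ of a unit vector $u$ is the law of $(\sqrt n\,u(\phi(x)))_{x\in\mathbb T}$, where $\phi:\mathbb T\to G$ is a uniformly random covering map. We fix a metric $\dist$ for weak convergence of such laws.
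\end{definition}

The analogue of Berry's conjecture \cite{Berry} in this setting, put forward by Elon \cite{Elon1}, is that $\nu_u$ is close to $\gamma_{E,1}$. The following theorem gives this up to the value of the variance.

\begin{theorem}[Backhausz--Szegedy \cite{BS}]\label{bs}
If $w=o(1)$, then
$$\sup_{E,u}\ \min_{0\le\sigma\le1}\dist(\nu_u,\gamma_{E,\sigma})\to0$$
in probability, where $E\in\mathcal K$ and $u$ ranges over the $w$-quasimodes at energy $E$.
\end{theorem}

The deficit $1-\sigma^2$ is the mass that $u$ places on $o(n)$ vertices, and Theorem \ref{bs} says nothing about it. For exact eigenvectors it is now known to vanish. This was shown by He, Huang and Yau \cite{HHY} for the extreme eigenvectors, and recently by He, Huang and Wang \cite{HHW} in the bulk, jointly for any fixed number of eigenvectors with nearby eigenvalues. See \cite{DM} for versions of Theorem \ref{bs} on other random graphs.

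The corresponding question for quasimodes is well known on compact hyperbolic surfaces. Brooks and Lindenstrauss \cite{BL2} conjectured that quasimodes of frequency $r$ and width $o(1/\log r)$ equidistribute, while at width comparable to $1/\log r$ there are quasimodes with positive mass on a closed geodesic \cite{Brooks}, \cite{EN}. On regular graphs with few short cycles, the deterministic arguments of \cite{BL1}, \cite{GS} rule out concentration of eigenvectors on sets whose size is a small power of $n$. To our knowledge, no bound was available for all sets of size $o(n)$ and all vectors in a window of logarithmic width. Such a window has dimension about $n/\log n$, and contains unit vectors with coordinates of size about $(\log n)^{-1/2}$.

We will use the following facts about $R(z):=(A-z)^{-1}$. For non-real $z$, define $\xi=\xi(z)$ and $m=m(z)$ by
$$z=\xi^{-1}+q\xi,\qquad |\xi|<q^{-1/2},\qquad m:=-\frac{\xi}{1-\xi^2}.$$
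The resolvent of $\mathbb T$ has the entry $m\xi^t$ at pairs of vertices at distance $t$.

\begin{theorem}[Huang--Yau]\label{hy}
There is $0<b<1$, depending only on $d$, such that the following holds a.a.s.
\begin{enumerate}
\item[(i)] For $2\le j\le n$, the $j$-th largest eigenvalue of $A$ is within $n^{-b}$ of the point $x\in[-2\sqrt q,2\sqrt q]$ with $\rho([x,\infty))=j/n$.
\item[(ii)] For every $z$ with $|z|\le2d$ and $\Im z\ge n^{-b}$, all but at most $n^{1-b}$ edges $xy$ satisfy
$$|R_{xx}-m|+|R_{yy}-m|+|R_{xy}-m\xi|\le n^{-b}.$$
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is \cite[Theorem 1.2]{HY}. Part (ii) is the local law \cite[Theorem 4.2]{HY}, applied to the edges whose neighborhood of logarithmic radius is a tree; see also \cite[Section 2]{HMY}.
\end{proof}

\subsection{Main results}

For $0\le\tau<\infty$, let $\Theta(\tau)$ be the norm of the operator on $L^2[-1,1]$ with kernel
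$$\frac{\sin\tau(x-y)}{\pi(x-y)},$$
and put $\Theta(\infty):=1$. Equivalently, $\Theta(\tau)$ is the largest fraction of $\int|\hat\varphi|^2$ that can lie in $[-\tau,\tau]$, where $\hat\varphi(x):=\int_{-1}^1\varphi(y)e^{\ii xy}\,dy$. The function $\Theta$ increases continuously and strictly from $0$ to $1$. For $0<\tau<\infty$ the extremal $\varphi$ can be taken real, even and smooth on $[-1,1]$; see \cite{SP}.

\begin{theorem}[Mass on small sets]\label{main}
Fix $E\in\mathcal K$ and $0<\alpha\le1$. Let $I=[E-w,E+w]$, where $w=o(1)$ and
\begin{equation}\label{tau}
\frac{w\log_qn}{\sqrt{4q-E^2}}\to\tau\in[0,\infty].
\end{equation}
Let $s=n^{\alpha+o(1)}$ with $s=o(n)$. Then
$$\max_{|S|\le s}\|1_SP_I\|^2\to\Theta(\alpha\tau)$$
in probability.
\end{theorem}

The left-hand side is the largest mass that a unit vector in the range of $P_I$ can place on $s$ vertices. The case $\alpha=1$ determines the variance in Theorem \ref{bs}.

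\begin{corollary}[Berry's law for quasimodes]\label{berry}\
\begin{enumerate}
\item[(i)] If $w=o(1/\log n)$, then $\sup_{E,u}\dist(\nu_u,\gamma_{E,1})\to0$ in probability, where $E\in\mathcal K$ and $u$ ranges over all $w$-quasimodes at energy $E$.
\item[(ii)] Let $E,I,\tau$ be as in Theorem \ref{main}, with $\tau>0$. Then the set of local distributions of the unit vectors in the range of $P_I$ converges in probability, in the Hausdorff metric, to
$$\{\gamma_{E,\sigma}:\ 1-\Theta(\tau)\le\sigma^2\le1\}.$$
\end{enumerate}
\end{corollary}

By (ii), the hypothesis on $w$ in (i) cannot be weakened. Our second theorem controls every order statistic of a quasimode, with no logarithmic loss in the dependence on $w$.

\begin{theorem}[Order statistics of quasimodes]\label{order}
There is $0<c_0\le b/2$, depending only on $d$, such that a.a.s.\ the following holds. For all $E\in\mathcal K$, all $w\ge0$, all $w$-quasimodes $u$ at energy $E$, and all $1\le s\le n$,
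$$u^*(s)^2\ll\frac{w+(s/n)^{c_0}}{s}.$$
\end{theorem}

\begin{corollary}[Spectral projections]\label{lp}
Fix $2<p<2/(1-c_0)$. Then a.a.s.\ every interval $I\subset\mathcal K$ containing an eigenvalue satisfies
$$\|P_I\|_{\ell^2\to\ell^p}\asymp|I|^{1/2}+n^{1/p-1/2}.$$
In particular, $\|u\|_p\ll n^{1/p-1/2}\|u\|$ on the span of any $\lfloor n^{2/p}\rfloor$ consecutive eigenvectors with eigenvalues in $\mathcal K$.
\end{corollary}

Thus consecutive eigenvectors form $\Lambda(p)$ systems of the same size as the random subsystems of Bourgain \cite{Bourgain}. For comparison, the deterministic method of Brooks and Le Masson \cite{BLM} works with windows of length about $1/\log n$.

These results come from a comparison between the resolvent of $G$ and that of a much sparser graph. For a subgraph $H$, let $A^H_t$ be the matrix whose $xy$ entry counts the non-backtracking walks of length $t$ in $H$ between $x$ and $y$. Formally, $m\sum_t\xi^tA^H_t$ is the resolvent on $V(H)$ of the graph obtained by replacing every missing edge at $H$ with an infinite tree.

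\begin{theorem}[Replacement theorem]\label{replace}
There are $\kappa,\eps_0>0$, depending only on $d$, such that a.a.s.\ the following holds. Let $\eps\in[n^{-b},\eps_0]$ be a power of two, let $T:=\lceil\eps^{-2\kappa}\rceil$, and let $f$ be a real unit vector supported on a set $S$ with $|S|\le\eps n$. Then $G$ has a subgraph $H$ with $S\subset V(H)$ and $|V(H)|\le\eps^{1/3}n$ such that
\begin{equation}\label{rep1}
\Big\|1_{V(H)}R(z)f-m\sum_{t=0}^T\xi^tA_t^Hf\Big\|\le\eps^{1/20}
\end{equation}
whenever $|z|\le2d$ and $\eps^\kappa\le\Im z\le1$, and such that for $0\le t\le T$,
\begin{equation}\label{rep2}
q^{-t/2}|\langle f,A_t^Hf\rangle|\ll(t+1)^6\min\big(1,\ |S|q^{-t/2}+T^{-8}\big).
\end{equation}
\end{theorem}

Our argument has a loose parallel in the four moment theorem for eigenvectors of Tao and Vu \cite{TV}. They study eigenvectors through the coefficients of spectral projections, and show that delocalization allows one to exchange the matrix entries for those of a solvable model. In our problem delocalization is the goal, and it can fail. We therefore exchange only those entries at which the wave emitted by $f$ has already become delocalized. The role of the matching moments is played by Theorem \ref{hy}(ii).

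Several other ingredients have a history. Tree extensions, and the switching of boundary edges with random ones, are central to \cite{BHY}, \cite{HY}, where they are used around a single vertex. The division into heavy and light parts, followed by a union bound over a net, goes back to Kahn and Szemer\'edi \cite{FKS}. The passage to non-backtracking waves is used in \cite{Ana}, and our decoupling step is that of \cite{BT}. Polynomials of logarithmic degree in $A$ are the main tool of \cite{BL1}, \cite{GS}. What is new is that the replacement holds for all sparse $f$ at once, with a subgraph adapted to $f$.

\begin{remark}
We do not treat windows at the spectral edge, and we prove nothing about surfaces. We expect Corollary \ref{lp} to hold for every fixed $p>2$, but our argument only gives $p$ close to $2$.
\end{remark}

Theorem \ref{main} is deduced from Theorems \ref{order} and \ref{replace} in Section \ref{main-sec}. We prove Theorem \ref{replace} in Section \ref{replace-sec}, Theorem \ref{order} in Section \ref{order-sec}, and the corollaries in Section \ref{cor-sec}.

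\section{Proof of Theorem \ref{main}}\label{main-sec}

The quantity in the theorem is at most $1$ and increases with $I$, so we may assume $\tau<\infty$. Write $E=2\sqrt q\cos\theta_0$ with $0<\theta_0<\pi$. Under the substitution $\lambda=2\sqrt q\cos\theta$, the window $I$ becomes an arc $\mathcal I\subset(0,\pi)$ with endpoints $\theta_0\pm(\tau+o(1))/\ell$. By duality, $\|1_SP_I\|$ is the maximum of $\|P_If\|$ over real unit vectors $f$ supported on $S$. We first take $s=n^\alpha$ with $\alpha<1$.

We begin with the upper bound. Fix $\delta>0$, and let $\eps$ be the least power of two exceeding $\max(n^{-b},n^{\alpha-1})$. Assume the conclusions of Theorems \ref{hy} and \ref{replace}, and let $f$ be a real unit vector supported on at most $n^\alpha$ vertices. All estimates below are uniform in $f$, and $c>0$ denotes a constant that may change from line to line.

Take the spectral measure of $f$, discard its atom at $d$, and move any mass outside $[-2\sqrt q,2\sqrt q]$ to the nearest endpoint. Let $\mu$ be the even measure on $\R/2\pi\mathbb Z$ whose image under $\theta\mapsto2\sqrt q\cos\theta$ is the resulting measure. Then $\mu$ has mass at most $1$, and $\|P_If\|^2=2\mu(\mathcal I)$. On the circle $|\zeta|=1-\ell^{-2}$, consider
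$$F(\zeta):=\int\frac{1-\zeta^2}{1-2\zeta\cos\theta+\zeta^2}\,d\mu(\theta).$$
Its real part is the Poisson integral of $\mu$.

Put $z=\sqrt q(\zeta+\zeta^{-1})$, so that $\xi=\zeta/\sqrt q$. The integrand equals $-(1-\zeta^2)/(\xi(\lambda-z))$. The discarded atom has mass at most $\eps$. Mass was moved by at most $n^{-b}$, while $z$ has distance $\gg\ell^{-4}$ from $[-2\sqrt q,2\sqrt q]$. Hence
$$F(\zeta)=-\frac{1-\zeta^2}{\xi}\langle f,R(z)f\rangle+O(n^{-c}).$$
If $|\Im z|\ge\eps^\kappa$, then \eqref{rep1} and its complex conjugate give
$$F(\zeta)=\frac{1-\zeta^2}{1-\zeta^2/q}\sum_{t=0}^T\zeta^tq^{-t/2}\langle f,A^H_tf\rangle+O(n^{-c}).$$
By \eqref{rep2}, the terms with $t>(2\alpha+\delta)\ell$ contribute $O(\ell^6n^{-\delta/2}+T^{-1})$, and the other coefficients are $O(\ell^6)$. The Taylor coefficients of the prefactor decay exponentially, so we may truncate it at degree $\delta\ell$. We obtain a polynomial $F_0$ of degree at most $2(\alpha+\delta)\ell$, with real coefficients of size $O(\ell^6)$, such that $F=F_0+O(n^{-c})$. The points with $|\Im z|<\eps^\kappa$ form two arcs of length $O(\ell^2\eps^\kappa)$, and both $F'$ and $F_0'$ are $O(\ell^{O(1)})$. So the approximation holds on the whole circle.

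After adding a constant of size $O(n^{-c})$, the function $\Re F_0((1-\ell^{-2})e^{\ii\theta})$ becomes an even trigonometric polynomial that dominates $\Re F\ge0$. By the Fej\'er--Riesz theorem it equals $|Q(e^{\ii\theta})|^2$ for a polynomial $Q$ of degree at most $2(\alpha+\delta)\ell$. Let $\mathcal I'$ be the $\ell^{-3/2}$-neighborhood of $\mathcal I$. The Poisson kernel has all but $o(1)$ of its mass within $\ell^{-3/2}$ of the origin, so
$$\mu(\mathcal I)\le\int_{\mathcal I'}|Q|^2\frac{d\theta}{2\pi}+o(1),\qquad\int_{-\pi}^\pi|Q|^2\frac{d\theta}{2\pi}\le1+o(1).$$

To separate $\theta_0$ from $-\theta_0$, let $\chi(\theta):=((1+e^{\ii(\theta-\theta_0)})/2)^{\lfloor\sqrt\ell\rfloor}$. Then $|\chi|=1-o(1)$ on $\mathcal I'$, and $|\chi(\theta)|^2+|\chi(-\theta)|^2\le1+o(1)$ everywhere. As $|Q|^2$ is even,
$$\int_{-\pi}^\pi|Q\chi|^2\frac{d\theta}{2\pi}\le\frac12+o(1).$$
The polynomial $Q\chi$ has degree at most some $N=(2(\alpha+\delta)+o(1))\ell$, and $\mathcal I'$ has half-length $\Delta=(\tau+o(1))/\ell$. The fraction of $\int|Q\chi|^2$ lying in $\mathcal I'$ is therefore at most the norm of the matrix
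$$\Big(\frac{\sin\Delta(j-j')}{\pi(j-j')}\Big)_{0\le j,j'\le N}.$$
After rescaling the indices to $[-1,1]$, the associated step kernels converge uniformly to the kernel defining $\Theta((\alpha+\delta)\tau)$. Thus $\|P_If\|^2\le\Theta((\alpha+\delta)\tau)+o(1)$. Since $\delta$ is arbitrary, the upper bound follows.

For the lower bound we may assume $\tau>0$. Let $\varphi$ be the extremal function for $\Theta(\alpha\tau)$. Put $r:=\lfloor\alpha\ell\rfloor-2$, so that balls of radius $r$ have at most $n^\alpha$ vertices, and let
$$\Phi(\theta):=\sum_{|j|\le r}\varphi(j/r)e^{\ii j\theta}.$$
Then $\Phi(x/r)/r\to\hat\varphi(x)$, and summation by parts gives $|\Phi(\theta)|\ll\min(r,1/|\theta|)$ on $[-\pi,\pi]$. Define a real polynomial $Q_1$ of degree at most $r$ by
$$Q_1(2\sqrt q\cos\theta):=\Phi(\theta-\theta_0)+\Phi(\theta+\theta_0)=2\sum_{|j|\le r}\varphi(j/r)\cos(j\theta_0)\cos(j\theta).$$
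This Chebyshev expansion shows that $Q_1(d)^2\ll q^r=o(n)$, and that $Q_1$ and $Q_1'$ are $O(\ell^{O(1)})$ within distance $n^{-b}$ of $[-2\sqrt q,2\sqrt q]$. In the variable $\theta\in[0,\pi]$, the law $\rho$ has a continuous density $\varrho$ with $\varrho(\theta_0)>0$, and $\Phi(\theta+\theta_0)=O(1)$. Theorem \ref{hy}(i) and dominated convergence now give
\begin{align*}
\frac1n\tr Q_1(A)^2&=r\varrho(\theta_0)\Big(\int_\R|\hat\varphi|^2+o(1)\Big),\\
\frac1n\tr P_IQ_1(A)^2&=r\varrho(\theta_0)\Big(\int_{-\alpha\tau}^{\alpha\tau}|\hat\varphi|^2+o(1)\Big).
\end{align*}
So some non-zero column $f$ of $Q_1(A)$ has $\|P_If\|^2\ge(\Theta(\alpha\tau)-o(1))\|f\|^2$. It is supported in a ball of radius $r$, as required.

By monotonicity in $s$ and continuity of $\Theta$, we have proved the theorem for $\alpha<1$, and the lower bound for $\alpha=1$. Finally, fix small $\eps,\delta>0$ and let $u$ be a unit vector in the range of $P_I$. Its $n^{1-\delta}$ largest coordinates carry mass at most $\Theta(\tau)+o(1)$. By Theorem \ref{order},
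$$\sum_{n^{1-\delta}<s\le\eps n}u^*(s)^2\ll w\delta\log n+\eps^{c_0}.$$
Letting $\delta\to0$ slowly, we find that for each fixed $\eps$, a.a.s.\ all such $u$ satisfy
\begin{equation}\label{fixed-eps}
\sum_{s\le\eps n}u^*(s)^2\le\Theta(\tau)+O(\eps^{c_0})+o(1),
\end{equation}
with an implied constant independent of $\eps$. This gives the upper bound for $\alpha=1$. \qed

\section{Proof of the replacement theorem}\label{replace-sec}

\subsection{Heuristic discussion}

This subsection is only motivation. Up to a small error there are $\exp(O(\eps n\log\frac1\eps))$ choices of $f$, so we would like an estimate for a single $f$ which fails with much smaller probability than the reciprocal of this number. A direct comparison of $G$ with a tree cannot be that reliable. For instance, $f$ could be a spherical wave which contracts to a point and then expands back to $S$.

We therefore follow the wave emitted by $f$, and reveal the edges of $G$ wherever its amplitude exceeds $k^{-1/2}$, with $k=\eps^{1/2}n$. This produces a subgraph $H$ with roughly $k$ vertices. The wave which leaves $H$ is shared among many edges, none of which matters individually. If we exchange these edges with random ones, the wave is injected at random places into an independent graph. It then comes back to $H$ only with a probability that is almost exponentially small in $k$, which is enough for the union bound.

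It remains to understand $H$. Small subgraphs of $G$ are close to forests, and in a forest two vertices are joined by at most one non-backtracking walk. So $\langle f,A_t^Hf\rangle$ should be at most about $|S|$, which is negligible against $q^{t/2}$ once $t>2\log_q|S|$. The spectral measure of $f$ is thus nearly band-limited, and this is the source of the sine kernel.

\subsection{Formal proof}

We use the configuration model \cite{Bollobas}. Each vertex has $d$ half-edges, and $J$ is a uniformly random perfect matching of the $dn$ half-edges, which we identify with its permutation matrix. If $K$ is the $n\times dn$ incidence matrix of vertices and half-edges, then $A=KJK^*$. The graph is simple with probability $\gg1$, and conditionally on this it has the law of $G$.

We start with the geometry of small subgraphs. The first lemma is standard.

\begin{lemma}\label{sparse}
There is $C=C(d)$ such that a.a.s.\ every set of $v\le n/4$ vertices spans at most $v+Cv/\log(n/v)$ edges.
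\end{lemma}

\begin{proof}
For $j\le dv/2$, the expected number of $v$-sets spanning at least $j$ edges is at most
$$\binom nv2^{dv}(2v/n)^j\le C_1^v(v/n)^{j-v},$$
where $C_1=C_1(d)$. Take the least $j$ exceeding the bound in the lemma. For large $C$ the right-hand side is at most $2^{-v}$, and for each fixed $v$ it is $O(1/n)$. So its sum over $v$ is $o(1)$.
\end{proof}

Let $\Omega$ be the event that the graph is simple and satisfies the conclusions of Theorem \ref{hy} and Lemma \ref{sparse}. To prove that a property holds a.a.s.\ for $G$, it suffices to show that in the configuration model it fails on $\Omega$ with probability $o(1)$. From now on $\eps\in[n^{-b},\eps_0]$, with $\eps_0$ sufficiently small.

\begin{definition}[Guarded orientation]
Let $g\ge1$. A \emph{$g$-guarded orientation} of a simple graph $H$ consists of a matching in $H$, whose edges are called \emph{cuts}, and a partially defined \emph{parent} map $\pa:V(H)\to V(H)$, with the following properties.
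\begin{itemize}
\item The map $x\mapsto\{x,\pa(x)\}$ is a bijection from the domain of $\pa$ to the edges of $H$ which are not cuts.
\item The vertices $\pa^j(x)$, where $x$ is an endpoint of a cut and $0\le j\le g$, are all defined, and are distinct for distinct pairs $(x,j)$. They are called \emph{guards}.
\end{itemize}
\end{definition}

\begin{lemma}\label{orient}
There is an integer $g\gg\log(1/\eps)$ such that, on $\Omega$, every subgraph $H$ with at most $\eps^{1/3}n$ vertices has two $g$-guarded orientations with disjoint sets of guards.
\end{lemma}

\begin{proof}
Every subgraph of $H$ with $v$ vertices has at most $(1+\beta)v$ edges, where $\beta:=3C/\log(1/\eps)$. Let $g$ be the largest integer with $4g+4\le1/(4\beta)$. We delete the vertices of $H$ successively, defining both orientations as we go.

If the current graph has a vertex of degree at most one, we delete it, and take its neighbor (if any) as its parent. If it has a component which is a cycle, we define $\pa$ to be a rotation of the cycle by one step, and delete the cycle.

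Suppose that neither step applies and that $v>0$ vertices remain. The sum of $\deg x-2$ over these vertices is at most $2\beta v$. So at most $2\beta v$ vertices have degree three or more, and their total degree is at most $6\beta v$. The vertices of degree two thus form at most $3\beta v$ paths. One of these paths, say $x_1,\dots,x_r$, has
$$r\ge\frac{1-2\beta}{3\beta}\ge4g+4.$$
Declare $x_{g+1}x_{g+2}$ a cut in the first orientation, and $x_{3g+3}x_{3g+4}$ a cut in the second. In each orientation, the parent of $x_j$ is its neighbor in the direction away from the cut. The new guards are $x_1,\dots,x_{2g+2}$ and $x_{2g+3},\dots,x_{4g+4}$ respectively. Delete $x_1,\dots,x_r$ and continue.
\end{proof}

\begin{lemma}[Counting walks]\label{walks}
Let $H$ have maximum degree at most $d$ and a $g$-guarded orientation, and suppose $q^{g/2}\ge16(t+1)^2$. Then for every $S\subset V(H)$,
$$\|A_t^H\|\ll(t+1)^4q^{t/2},\qquad\|1_SA_t^H1_S\|\ll(t+1)^6\big(|S|+q^{(t-g)/2}\big).$$
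\end{lemma}

\begin{proof}
Let $U\delta_x:=\delta_{\pa(x)}$, with $U\delta_x:=0$ if $x$ has no parent. A vertex has at most $2q^j$ preimages under $\pa^j$, so $\|U^j\|\le2q^{j/2}$. Let $Z$ be the adjacency matrix of the cuts, and $\Pi$ the projection to their endpoints. Then $\|Z\|\le1$, and $\|U^g\Pi\|\le1$ because the guards are distinct. Put
$$\mathcal U:=\sum_{j=0}^tq^{-j/2}U^j,\qquad\mathcal L:=\sum_{g<j\le t}q^{-j/2}U^j\Pi,$$
and set $\mathcal W:=\mathcal U^*\mathcal U$ and $\mathcal Y:=\mathcal L^*\mathcal U+\mathcal U^*\mathcal L$. These matrices have non-negative entries, and
$$\|\mathcal W\|\le4(t+1)^2,\qquad\|\mathcal Y\|\le8(t+1)^2q^{-g/2}\le\tfrac12.$$

Split a non-backtracking walk of length $t$ at the cuts that it crosses. A step from a parent to a child cannot be followed by a step to a parent. So each piece is an ascent followed by a descent, either of which may be empty. Call an ascent or descent \emph{long} if it has more than $g$ steps.

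Consider a piece between two crossings. It goes from a cut endpoint $x$ up to $\pa^j(x)=\pa^{j'}(x')$, and then down to a cut endpoint $x'$. If $j,j'\le g$, then $(x,j)=(x',j')$ and the walk backtracks. So every such piece has a long ascent or a long descent.

Give each walk the weight $q^{-t/2}$. The walks with at least two crossings are then dominated entrywise by $\sum_{j\ge1}\mathcal WZ(\mathcal YZ)^j\mathcal W$. Those with one crossing, which is preceded by a long descent or followed by a long ascent, are dominated by $\mathcal WZ\mathcal Y+\mathcal YZ\mathcal W$. Both matrices have norm $O((t+1)^6q^{-g/2})$. The remaining walks are dominated by $\mathcal W+\mathcal WZ\mathcal W$, which gives the first bound.

For the second bound, we count the remaining walks with given endpoints. A walk with no crossing is determined by the length of its ascent. In a walk with one crossing, the first ascent ends at a guard, which determines the descent to the cut and the crossing. Such a walk is therefore determined by the lengths of its two ascents. So there are $O((t+1)^2)$ remaining walks between any two vertices, and their matrix restricted to $S$ has norm $O((t+1)^2|S|)$.
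\end{proof}

We turn to the exchange of edges. The concentration estimate that we need is the following.

\begin{lemma}[Random placement]\label{place}
Let $(h_j)$ be independent, with each $h_j$ uniform in its own block of $D$ coordinates, the blocks being disjoint. Let $a'=\sum_ja_j\delta_{h_j}$, where $\sum_j|a_j|^2\le1$ and $\max_j|a_j|\le k^{-1/2}$. Then for any matrix $M$ with $\|M\|\le1$ and any $y>0$,
$$\P\Big(\|Ma'\|>2\Big(\frac1D+\frac{\|M\|_F^2}{kD}\Big)^{1/2}+y\Big)\le2e^{-ky^2/8}.$$
\end{lemma}

\begin{proof}
We have $\|\E a'\|^2\le1/D$, so independence gives
$$\E\|Ma'\|^2\le\frac1D+\frac{\|M\|_F^2}{kD}.$$
Let $\mathcal A$ be the set of outcomes for which $\|Ma'\|$ is at most twice the square root of the right-hand side. Then $\P(\mathcal A)\ge1/2$. By Talagrand's inequality \cite[Theorem 4.1.1]{Talagrand}, the convex distance from $(h_j)$ to $\mathcal A$ is at most $x$ with probability at least $1-2e^{-x^2/4}$. This means that there is a probability measure on $\mathcal A$ under which the $j$-th coordinate differs from $h_j$ with probability $p_j$, where $\sum_jp_j^2\le x^2$. Since the blocks are disjoint, $a'$ is then within $x\sqrt{2/k}$ of the convex hull of the vectors associated with $\mathcal A$. Take $x=y\sqrt{k/2}$.
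\end{proof}

For a vector $a$ indexed by half-edges, define
$$\Gamma a:=K(J-\xi)a.$$
Thus if $h$ is a half-edge at $x$ whose partner is at $y$, then $\Gamma\delta_h=\delta_y-\xi\delta_x$. On the tree, $R\Gamma\delta_h$ vanishes on the side of $x$, so this source emits a wave in the direction of $h$ only. The next proposition says that a delocalized superposition of such sources behaves in the same way on $G$.

We regard a subgraph $H$ as a set of vertices $V(H)$ with a partial matching of their half-edges, and write $\partial H$ for the half-edges at $V(H)$ which are unmatched in $H$. Put
$$k:=\eps^{1/2}n.$$

\begin{proposition}[Exchanging the boundary]\label{swap}
Let $|z|\le2d$ and $\eps\le\eta:=\Im z\le1$. Let $H$ be given with $|V(H)|\le\eps^{1/3}n$, and let $J$ be uniform among the matchings extending $H$. Let $a$ be a deterministic complex vector supported on $\partial H$, with $\|a\|\le1$ and $\|a\|_\infty\le k^{-1/2}$. Then on $\Omega$, outside an event of probability $O(\eps^{-1}\exp(-\eps^{3/4}n))$, we have
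\begin{align}
\|1_{V(H)}R\Gamma a\|&\ll\eta^{-2}\eps^{1/12},\label{sw1}\\
\|R\Gamma a\|&\ll\eta^{-1/2}\|a\|+\eta^{-2}\eps^{1/12}.\label{sw2}
\end{align}
\end{proposition}

\begin{proof}
Let $D:=\lfloor\eps^{-1/3}/2\rfloor$. Assign to the elements $h\in\partial H$ disjoint blocks of $D$ half-edges at vertices outside $V(H)$; there is room since $D|\partial H|\le dn/2$. Choose $\omega(h)$ uniformly in the block of $h$, independently for each $h$, and let $\omega$ be the product of the transpositions $(h\ \omega(h))$. Let $J'$ be an independent uniform matching extending $H$. Then $\omega J'\omega$ is also such a matching, so we may take
$$J=\omega J'\omega.$$
Let $A',R'$ be the adjacency matrix and resolvent of $J'$. Put $a':=\omega a$ and $W:=\omega(\partial H)$. Let $Y$ consist of the half-edges at $V(H)$ and their $J'$-partners, and let $X:=Y\cup W\cup J'W$. Then $|X|\ll\eps^{1/3}n$, and $J=J'$ outside $X$.

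We will show that $R\Gamma a$ is close to
$$\psi:=R'K(J'-\xi)a'.$$
Write
\begin{equation}\label{psi}
K^*\psi=-\xi J'a'+Ma',\qquad M:=K^*R'K(J'-\xi)+\xi J'.
\end{equation}
The matrix $M$ depends only on $J'$, and $\|M\|\ll\eta^{-1}$.

\emph{Step 1: the diagonal.} If $h$ is at $x$ and $J'h$ is at $y$, then
$$M_{hh}=R'_{xy}-\xi R'_{xx},\qquad(J'M)_{hh}=R'_{yy}-\xi R'_{xy}+\xi.$$
Both expressions vanish when the entries of $R'$ are replaced by their values on the tree. Since $R-R'$ has rank $O(\eps^{1/3}n)$ and norm at most $2/\eta$, we have $\|R-R'\|_F^2\ll\eta^{-2}\eps^{1/3}n$. By Theorem \ref{hy}(ii) and $\eps\ge n^{-b}$, the event $\Omega$ therefore implies
\begin{equation}\label{diag}
\sum_h\big(|M_{hh}|^2+|(J'M)_{hh}|^2\big)\ll\eta^{-2}\eps^{1/3}n.
\end{equation}
This is a property of $J'$ alone. We now fix any $J'$ with this property, make no further use of $\Omega$, and use only the randomness of $\omega$.

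\emph{Step 2: decoupling.} Let $M_0$ be one of $\eta M$, $\eta J'M$ and $J'$, divided by a constant so that $\|M_0\|\le1$. We claim that
\begin{equation}\label{claim}
\|1_YM_0a'\|+\|1_WM_0a'\|\ll\eps^{1/12}
\end{equation}
outside an event of the stated probability.

Apply Lemma \ref{place} with $y=\sqrt8\,\eps^{1/8}$. For any fixed contraction whose squared Frobenius norm is $O(\eps^{1/3}n)$, it gives the bound $O(\eps^{1/12})$ with failure probability at most $2\exp(-\eps^{3/4}n)$. This applies to $1_YM_0$. It also applies to the diagonal part $M_0^{\rm diag}$ of $M_0$, by \eqref{diag} and because $J'$ has zero diagonal. Next, if $\mathcal J$ is a uniformly random subset of $\partial H$, then
$$1_WM_0a'=M_0^{\rm diag}a'+4\,\E_{\mathcal J}\,1_{\omega(\mathcal J)}M_0\,\omega1_{\partial H\setminus\mathcal J}a.$$
For fixed $\mathcal J$, the contraction $1_{\omega(\mathcal J)}M_0$ has rank at most $|\partial H|$ and is independent of the vector to which it is applied. So the vector under the expectation has norm $O(\eps^{1/12})$, except with probability $2\exp(-\eps^{3/4}n)$, and its norm is always at most $1$. By Markov's inequality, the proportion of exceptional $\mathcal J$ exceeds $\eps$ with probability at most $2\eps^{-1}\exp(-\eps^{3/4}n)$. This proves \eqref{claim}. The three choices of $M_0$ together give
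\begin{equation}\label{small}
\|1_XMa'\|\ll\eta^{-1}\eps^{1/12},\qquad\|1_{Y\cup W}J'a'\|\ll\eps^{1/12}.
\end{equation}

\emph{Step 3: returning to $J$.} By \eqref{psi},
\begin{align*}
(A-z)\psi&=K(J'-\xi)a'+K(J-J')K^*\psi\\
&=K(1-\xi J)J'a'+K(J-J')1_XMa'.
\end{align*}
On the other hand, $\Gamma a=K(1-\xi J)Ja=K(1-\xi J)\omega J'a'$. As $\omega$ is the identity outside $Y\cup W$, the bounds \eqref{small} give $\|(A-z)\psi-\Gamma a\|\ll\eta^{-1}\eps^{1/12}$. Hence
$$\|\psi-R\Gamma a\|\ll\eta^{-2}\eps^{1/12}.$$
By \eqref{psi} and \eqref{small} we have $\|1_{V(H)}\psi\|\le\|1_YK^*\psi\|\ll\eta^{-1}\eps^{1/12}$, and \eqref{sw1} follows. Finally, $(J'-\xi)a'$ is supported on $X$, so
$$\eta\|\psi\|^2=|\Im\langle\psi,(A'-z)\psi\rangle|\ll\|a\|\,\|1_XK^*\psi\|\ll\|a\|\big(\|a\|+\eta^{-1}\eps^{1/12}\big).$$
This gives \eqref{sw2}.
\end{proof}

We can now construct $H$. Recall that $T=\lceil\eps^{-2\kappa}\rceil$. The exponents in expressions $T^{O(1)}$ below are absolute constants. We take $\kappa$ small in terms of $d$, and then $\eps_0$ small. In particular we arrange that $q^{g/2}\ge T^8$ in Lemma \ref{orient}, so that Lemma \ref{walks} applies for all $t\le T$. Since $|\Im z|\le|\xi|^{-1}-q|\xi|$, for $\eps^\kappa\le\eta=\Im z\le1$ we have
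\begin{equation}\label{damp}
\sqrt q\,|\xi|\le e^{-c\eta},\qquad\eta^{-1}\le T^{1/2},
\end{equation}
where $c=c(d)>0$.

Fix a set $S$ with $|S|\le\eps n$ and a real unit vector $f$ supported on $S$. Start with the graph $H$ that has vertex set $S$ and no edges. Call a vertex $x$ of the current graph \emph{heavy} if
$$q^{-t/2}(A_t^H|f|)(x)>k^{-1/2}\quad\text{for some }0\le t\le T.$$
As long as some heavy vertex has a half-edge in $\partial H$, reveal the partner of the first such half-edge, and add the resulting edge and its endpoint to $H$. Abandon the process if $H$ ceases to be simple, violates Lemma \ref{sparse}, or has more than $\eps^{1/3}n$ vertices.

On $\Omega$ the process is not abandoned. Indeed, heavy vertices remain heavy, and every revealed edge meets one. While $|V(H)|\le\eps^{1/3}n$, Lemmas \ref{orient} and \ref{walks} bound the number of heavy vertices by
$$k\sum_{t\le T}q^{-t}\|A_t^H\|^2\ll kT^9.$$
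So in fact $|V(H)|\le\eps n+O(kT^9)\le\eps^{1/3}n/2$, and each step adds at most one vertex.

Let $H=H(S,f)$ be the final graph. Conditionally on the process, $J$ is uniform among the matchings extending $H$. By the stopping rule,
\begin{equation}\label{light}
q^{-t/2}\,\|1_{\partial H}K^*A_t^H|f|\,\|_\infty\le k^{-1/2}\qquad(0\le t\le T).
\end{equation}

The \emph{successors} of a half-edge $h$ are the $q$ half-edges other than $Jh$ at the vertex of $Jh$. Let $B:=(K^*K-1)J$, which sends $\delta_h$ to the indicator of its successors. From $z=\xi^{-1}+q\xi$ and $KK^*=d$ one checks that
\begin{equation}\label{step}
\Gamma a=\xi\Gamma Ba-\xi(A-z)KJa,\qquad Rf=mf-mR\Gamma K^*f.
\end{equation}
Let $1_H$ be the projection to the half-edges matched in $H$, and put $a_t:=(B1_H)^tK^*f$. These vectors depend only on $H$ and $f$. Counting walks, we see that $KJ1_Ha_t=A_{t+1}^Hf$, and that $|a_t|\le K^*A_t^H|f|$ coordinatewise. Apply the first identity in \eqref{step} to $1_Ha_t$ for $0\le t<T$, and insert the result in the second. This gives
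$$Rf=m\sum_{t=0}^T\xi^tA_t^Hf-mR\Gamma a-m\xi^TR\Gamma a_T,\qquad a:=\sum_{t<T}\xi^t1_{\partial H}a_t.$$
By Lemma \ref{walks} and \eqref{damp}, the last term has norm at most $T^{O(1)}e^{-c\sqrt T}$. We also have $\|a\|\le T^{O(1)}$, and $\|a\|_\infty\le Tk^{-1/2}$ by \eqref{light}. Proposition \ref{swap}, applied conditionally on $H$ to $a/T^{O(1)}$, now bounds the left-hand side of \eqref{rep1} by $T^{O(1)}\eps^{1/12}$. The probability that this fails on $\Omega$ is $O(\eps^{-1}\exp(-\eps^{3/4}n))$.

We apply this to every $S$, to every $f$ in an $\eps$-net of the unit sphere of $\R^S$, and to every $z$ in an $\eps$-net of its domain. There are $\exp(O(\eps n\log\frac1\eps))$ choices. So the total failure probability is at most $\exp(-\eps^{3/4}n/2)$, and its sum over the $O(\log n)$ values of $\eps$ is $o(1)$.

For a general $f$ we use the graph $H$ of the nearest net point. With $H$ fixed, both terms in \eqref{rep1} are $T^{O(1)}$-Lipschitz in $f$ and in $z$, so \eqref{rep1} follows when $\kappa$ is small. The bound \eqref{rep2} follows from Lemma \ref{walks}. This proves Theorem \ref{replace}. \qed

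\section{Proof of Theorem \ref{order}}\label{order-sec}

Here we cannot afford the powers of $t$ in Lemma \ref{walks}. We avoid them by sending the wave only from parents to children, in which direction distinct walks of the same length never merge. Keep $\eps,\kappa,T,k,g$ as above. Fix $z$ with $\Re z\in\mathcal K$ and $\eps^\kappa\le\eta=\Im z\le1$. By compactness, $|\Im\xi|\gg1$.

Let $1\le|S|\le\eps n$, and let $f$ take the values $\pm|S|^{-1/2}$ on $S$ and vanish elsewhere. We claim that
\begin{equation}\label{flat}
\|R(z)f\|\ll\eta^{-1/2}
\end{equation}
on $\Omega$, outside an event of probability $O(\eps^{-1}\exp(-\eps^{3/4}n))$.

Let $H=H(S,f)$, and choose the two orientations of Lemma \ref{orient} by a rule depending only on $H$. Their sets of guards are disjoint, so $f$ is the sum of two of its restrictions, each vanishing on the guards of one orientation. It suffices to prove \eqref{flat} for one such restriction $f_1$, and we fix the corresponding orientation.

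Call a half-edge \emph{descending} if it leads from a parent to a child. Let $1_\downarrow$ be the projection to the descending half-edges, and $1_{\rm cut}$ the projection to the half-edges of cuts. At each $x$ in the support of $f_1$, let $h_x$ be the first half-edge that is descending or lies in $\partial H$. Define
$$a_0:=\sum_xf_1(x)\delta_{h_x},\qquad a_t:=(B1_\downarrow)^ta_0,\qquad v:=\sum_{t<T}\xi^ta_t.$$
A successor of a descending half-edge is descending, lies in $\partial H$, or belongs to a cut. So \eqref{step} gives
\begin{equation}\label{down}
R\Gamma a_0=R\Gamma1_{\partial H}v+R\Gamma1_{\rm cut}v+\xi^TR\Gamma a_T-\xi KJ1_\downarrow v.
\end{equation}

Distinct descending half-edges have disjoint sets of successors. Hence all the non-zero coordinates of the $a_t$ have magnitude $|S|^{-1/2}$, and $\|a_{t+1}\|^2=q\|1_\downarrow a_t\|^2$. Telescoping the latter identity, we get
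\begin{equation}\label{conserve}
q^{-t}\|a_t\|^2\le1,\qquad\sum_tq^{-t}\|1_{\partial H}a_t\|^2\le1.
\end{equation}
For each $h$, the non-zero numbers $|\xi^ta_t(h)|$ are distinct terms of a geometric progression of ratio at most $2^{-1/2}$. Their sum is comparable to the largest of them, so
$$|v(h)|^2\ll\sum_{t<T}|\xi|^{2t}|a_t(h)|^2.$$
Together with \eqref{conserve} and \eqref{damp}, this shows that
$$\|1_{\partial H}v\|\ll1,\qquad\|v\|\ll\eta^{-1/2}.$$

Now let $h$ be a half-edge of a cut, at the vertex $x$. Since $f_1$ vanishes on guards, $a_t(h)=0$ for $t\le g$. For $t>g$ we have $a_t(h)=a_{t-g}(h')$, where $h'$ leads from $\pa^g(x)$ to $\pa^{g-1}(x)$. The map $h\mapsto h'$ is injective. Thus $\|1_{\rm cut}a_t\|^2\le q^{t-g}$, and
$$\|1_{\rm cut}v\|^2\ll Tq^{-g}\le T^{-15}.$$

It follows that the last three terms in \eqref{down} have norm $O(\eta^{-1/2})$. For the first term, we again have $|a_t|\le K^*A_t^H|f|$, so $\|1_{\partial H}v\|_\infty\le Tk^{-1/2}$ by \eqref{light}. The vector $1_{\partial H}v/T$ is determined by $H$, $f$ and $z$, and \eqref{sw2} gives
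$$\|R\Gamma1_{\partial H}v\|\ll\eta^{-1/2}+T^2\eps^{1/12}\ll\eta^{-1/2}$$
with the required probability. So $\|R\Gamma a_0\|\ll\eta^{-1/2}$.

As $a_0$ is real, the imaginary part of $\Gamma a_0$ is $-(\Im\xi)f_1$. The matrix $R^*R$ is real, so $|\Im\xi|\,\|Rf_1\|\le\|R\Gamma a_0\|$. This proves \eqref{flat}. By the same union bound as before, a.a.s.\ \eqref{flat} holds for all admissible $\eps$, all such $S$ and $f$, and all $z$ in an $\eps$-net of their domain.

Let $u$ be a $w$-quasimode at energy $E\in\mathcal K$. If $w>1$ or $s>\eps_0n/2$, the trivial bound $u^*(s)^2\le1/s$ suffices. Otherwise, let $\eps$ be the least power of two which is at least $\max(s/n,n^{-b})$; note that $\eps\le2(s/n)^b$. Choose a net point $z$ within $\eps$ of $E+\ii\max(w,\eps^\kappa)$. Then $\eta\asymp w+\eps^\kappa$ and $\|(A-z)u\|\ll\eta$. Let $S$ index the $s$ coordinates of $u$ of largest magnitude, and give $f$ the signs of $u$. Then
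$$\sqrt s\,u^*(s)\le\langle u,f\rangle\le\|(A-z)u\|\,\|R(z)f\|\ll\eta^{1/2}\ll\big(w+(s/n)^{b\kappa}\big)^{1/2}.$$
The theorem follows with $c_0:=b\kappa$. \qed

\section{Proof of Corollaries \ref{berry} and \ref{lp}}\label{cor-sec}

We begin with Corollary \ref{berry}. Convergence in probability can be tested along subsequences. So we may fix a sequence of graphs for which Theorems \ref{bs} and \ref{order} hold, together with countably many prescribed instances of Theorem \ref{main} and \eqref{fixed-eps}.

By Theorem \ref{bs}, any sequence $u=u_n$ of $w$-quasimodes has a subsequence along which the energies converge to some $E$ and $\nu_u\to\gamma_{E,\sigma}$ for some $\sigma$. Along this subsequence,
\begin{equation}\label{defect}
1-\sigma^2=\lim_{L\to\infty}\lim_{n\to\infty}\sum_{x:\,|u(x)|>L/\sqrt n}u(x)^2=\lim_{\eps\to0}\limsup_{n\to\infty}\sum_{s\le\eps n}u^*(s)^2.
\end{equation}
The first equality follows from weak convergence and $\|u\|=1$. For the second, note that at most $n/L^2$ coordinates exceed $L/\sqrt n$ in magnitude, while any $\eps n$ of the others carry mass at most $\eps L^2$.

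By Theorem \ref{order}, the last sum in \eqref{defect} is $O(w\log n+\eps^{c_0})$. If $w=o(1/\log n)$ this forces $\sigma=1$, which proves (i).

In the setting of (ii), \eqref{fixed-eps} and \eqref{defect} show that every limit point has $\sigma^2\ge1-\Theta(\tau)$; for $\tau=\infty$ there is nothing to prove. Conversely, let $0<\tau'<\tau$ be rational, and let $I'\subset I$ be a window about $E$ satisfying \eqref{tau} with $\tau'$. Theorem \ref{main} with $s=n/\log n$ provides unit vectors in the range of $P_{I'}$ that have mass $\Theta(\tau')-o(1)$ on $o(n)$ vertices. By \eqref{defect}, and \eqref{fixed-eps} for $I'$, their local distributions converge to $\gamma_{E,\sigma}$ with $\sigma^2=1-\Theta(\tau')$. These values are dense in $[1-\Theta(\tau),1]$, and (ii) follows.

We turn to Corollary \ref{lp}. For a real unit vector $u$ in the range of $P_I$, Theorem \ref{order} gives
$$\|u\|_p^p\ll|I|^{p/2}\sum_{s\le n}s^{-p/2}+n^{-c_0p/2}\sum_{s\le n}s^{-(1-c_0)p/2}\ll|I|^{p/2}+n^{1-p/2},$$
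since $p>2$ and $(1-c_0)p<2$. This is the upper bound.

H\"older's inequality gives $\|P_I\|_{\ell^2\to\ell^p}\ge n^{1/p-1/2}$, which is the desired lower bound unless $|I|>n^{2/p-1}$. In that case $|I|>n^{-b/2}$, so Theorem \ref{hy}(i) gives $\tr P_I\gg n|I|$. Hence
$$\|P_I\|_{\ell^2\to\ell^p}^2\ge\|P_I\|_{\ell^2\to\ell^\infty}^2=\max_x(P_I)_{xx}\gg|I|.$$
Finally, Theorem \ref{hy}(i) shows that $\lfloor n^{2/p}\rfloor$ consecutive eigenvalues in $\mathcal K$ lie in an interval of length $O(n^{2/p-1})$. This gives the last assertion. \qed

\end{document}
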